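\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}
\newcommand{\X}{\mathbf X}
\newcommand{\A}{\mathbf A}
\newcommand{\B}{\mathbf B}
\newcommand{\D}{\mathbf D}
\newcommand{\F}{\mathbf F}
\newcommand{\R}{\mathbf R}
\newcommand{\T}{\mathbf T}
\newcommand{\W}{\mathbf W}
\newcommand{\Id}{\mathbf I}
\newcommand{\x}{\mathbf x}
\newcommand{\z}{\mathbf z}
\newcommand{\e}{\mathbf e}
\newcommand{\Ind}{\mathbb I}
\newcommand{\ep}{\varepsilon}

\title[Smallest Singular Value for Arbitrary Variance Profiles]
{On the Smallest Singular Value of Almost Square Random Matrices with an Arbitrary Variance Profile}
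\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let the entries of an $N\times n$ matrix be independent and centered, with $\E X_{ij}^4\le \E X_{ij}^2$. Suppose that the variances sum to at least $d_1$ in each column and to at most $d_2$ in each row. We prove that the smallest singular value exceeds $(1-\ep)(\sqrt{d_1}-\sqrt{d_2})$ with high probability as soon as $d_1-d_2\ge C(\ep)\log N$. The ratio $d_2/d_1$ may tend to one, and nothing is assumed about the sparsity pattern or the operator norm. The leading constant is attained whenever the row and column sums are constant, and the order $\log N$ cannot be lowered. The proof uses a local Marchenko--Pastur law at the hard edge which needs no spectral gap of the variance profile.
\end{abstract}
\maketitle

\section{Introduction}
The smallest singular value of a dense $N\times n$ matrix with i.i.d.\ standardized entries is described by two classical results. Bai and Yin \cite{BY} showed that it is equivalent to $\sqrt N-\sqrt n$ when $n/N\to y<1$, and K.~Tikhomirov \cite{KT} reduced their moment assumption to finite variance. Rudelson and Vershynin \cite{RV} obtained a lower bound of order $\sqrt N-\sqrt{n-1}$ for subgaussian entries and all $N\ge n$. Dabagia and Fernandez \cite{DF} extended it to independent entries of unit variance with bounded moments of some order above two.

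For sparse matrices, G\"otze and A.~Tikhomirov \cite{GT} considered entries with four moments, each retained with probability $p$. For $n/N\to y<1$ and $Np\ge B\log^2N$ they proved a lower bound of order $\sqrt{Np}$, outside the event that the operator norm is large. Dumitriu and Zhu \cite{DZ} found the Bai--Yin limit for sparse bipartite Erd\H os--R\'enyi graphs with $Np/\log N\to\infty$, and gave bounds for inhomogeneous models with bounded entries. The regime $Np\asymp\log N$ is studied in \cite{DWWZ}. In these papers the aspect ratio stays away from one. The same is needed to obtain a positive bound from the comparison theorems of Tropp \cite{Tr1,Tr2}.

Now let the variances be arbitrary, with column sums $d_1$ and row sums $d_2$. For entries bounded by one, Brailovskaya and van Handel \cite[Corollary 3.18]{BrvH} proved the lower bound
\begin{equation}\label{known}
\sqrt{d_1}-\sqrt{d_2}-Cd_1^{1/3}\log^{2/3}N .
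\end{equation}
For Gaussian entries of variance at most one, the theory of Bandeira, Boedihardjo and van Handel \cite{BBvH} gives the error $d_1^{1/4}\log^{3/4}N$. These bounds are positive only if $d_1-d_2$ exceeds $d_1^{5/6}$, respectively $d_1^{3/4}$, times a power of $\log N$. Even an error $\sqrt{\log N}$, as in the norm bounds of \cite{BvH}, would require $d_1-d_2\gtrsim\sqrt{d_1\log N}$.

We show that a difference $d_1-d_2$ of order $\log N$ is enough, however large $d_1$ is, and that it already gives the Bai--Yin constant.

Let $\X=(X_{ij})$ be a real $N\times n$ matrix with independent entries such that, for some $K>0$,
\begin{equation}\label{mom}
\E X_{ij}=0,\qquad \E X_{ij}^2=b_{ij},\qquad \E X_{ij}^4\le K^2b_{ij}.
\end{equation}
Any of the $b_{ij}$ may vanish. Condition \eqref{mom} holds if $|X_{ij}|\le K$, or if $X_{ij}$ is Gaussian with $3b_{ij}\le K^2$. It is preserved when the entries are multiplied by independent Bernoulli variables. We call $\sum_jb_{ij}$ the \emph{row sums} and $\sum_ib_{ij}$ the \emph{column sums}. The smallest singular value of $\X$ is $s_n=\min_{\|\x\|_2=1}\|\X\x\|_2$.

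\begin{thm}\label{main}
Assume \eqref{mom}. Suppose that all column sums are at least $d_1$ and all row sums are at most $d_2$, where $d_1>d_2>0$. Then for every $\ep\in(0,1)$ there are constants $C,c>0$, depending on $\ep$ only, such that
\begin{equation*}
\Pr\big\{s_n\le(1-\ep)(\sqrt{d_1}-\sqrt{d_2})\big\}\le N^C\exp\{-c(d_1-d_2)/K^2\}.
\end{equation*}
\end{thm}

\begin{thm}\label{limit}
Consider a sequence of matrices satisfying \eqref{mom}, with all column sums equal to $d_1$ and all row sums equal to $d_2$. The parameters $n,d_1,d_2,K$ may depend on $N$. If $(d_1-d_2)/(K^2\log N)\to\infty$, then
\begin{equation*}
\frac{s_n}{\sqrt{d_1}-\sqrt{d_2}}\to1\quad\text{in probability.}
\end{equation*}
\end{thm}

We state two special cases. In both, the $Y_{ij}$ are independent, with $\E Y_{ij}=0$, $\E Y_{ij}^2=1$ and $\E Y_{ij}^4\le\mu_4$.

\begin{cor}\label{pattern}
Let $X_{ij}=a_{ij}Y_{ij}$, where $(a_{ij})$ is any deterministic $0/1$ matrix with at least $d_1$ ones in each column and at most $d_2$ ones in each row. For every $Q\ge1$ and $\ep\in(0,1)$, the condition $d_1-d_2\ge C(Q,\ep)\mu_4\log N$ implies
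\begin{equation*}
\Pr\big\{s_n\le(1-\ep)(\sqrt{d_1}-\sqrt{d_2})\big\}\le N^{-Q}.
\end{equation*}
\end{cor}

\begin{cor}\label{dilute}
Let $N>n$ and $X_{ij}=\xi_{ij}Y_{ij}$, where the $\xi_{ij}$ are Bernoulli variables with mean $p>0$, independent of each other and of $(Y_{ij})$. Then
\begin{equation*}
\Pr\big\{s_n\le(1-\ep)\sqrt p(\sqrt N-\sqrt n)\big\}\le N^C\exp\{-c(N-n)p/\mu_4\}.
\end{equation*}
If $(N-n)p/(\mu_4\log N)\to\infty$, then $s_n/(\sqrt{Np}-\sqrt{np})\to1$ in probability.
\end{cor}
\begin{proof}[Proof of the corollaries]
In both cases \eqref{mom} holds with $K^2=\mu_4$. In the second case $d_1=Np$ and $d_2=np$.
\end{proof}

Corollary \ref{pattern} applies, for example, to rectangular band matrices. Compared with \cite[Theorem 1.2]{GT}, Corollary \ref{dilute} replaces $\log^2N$ by $\log N$, removes the term with the operator norm, identifies the constant, and allows $n/N\to1$.

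For particular profiles, such as the dense one, a smaller difference $d_1-d_2$ can suffice. For general profiles it cannot.

\begin{prop}\label{opt}
Let $d\ge2$ and $1\le k\le d$. Let $\X$ be block diagonal with $m$ independent standard Gaussian blocks of size $(d+k)\times d$, so that $d_1=d+k$ and $d_2=d$. Then, for an absolute constant $c>0$ and all $t\in(0,1)$,
\begin{equation*}
\Pr\big\{s_n>t(\sqrt{d_1}-\sqrt{d_2})\big\}\le\big(1-(ct)^{k+1}\big)^m.
\end{equation*}
In particular, if $d\le\sqrt N$ and $d_1-d_2=o(\log N)$, then $s_n/(\sqrt{d_1}-\sqrt{d_2})\to0$ in probability.
\end{prop}

The first step towards Theorem \ref{main} is a local law. For $\eta>0$ put
\begin{equation*}
\mathbf G=\eta(\X^*\X+\eta^2\Id)^{-1},\qquad \mathbf H=\eta(\X\X^*+\eta^2\Id)^{-1}.
\end{equation*}
Let $(g,h)$ be the unique positive solution of the Marchenko--Pastur system
\begin{equation}\label{MP}
g(\eta+d_1h)=1,\qquad h(\eta+d_2g)=1.
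\end{equation}

\begin{thm}\label{local}
For every $M\ge1$ there are constants $C,c_0>0$ with the following property. Assume \eqref{mom} with $K=1$, and let
\begin{equation*}
d_2\le d_1\le Md_2,\quad \eta\le M\sqrt{d_2},\quad d_1-d_2\le M\eta\sqrt{d_2},\quad 1\le u\le c_0\eta\sqrt{d_2}.
\end{equation*}
Suppose that the column sums are within $c_0u$ of $d_1$ and the row sums are within $c_0u$ of $d_2$. Then, with probability at least $1-(N+n)^Ce^{-u/2}$,
\begin{equation*}
\max_i\Big|\sum_jb_{ij}G_{jj}-d_2g\Big|+\max_j\Big|\sum_ib_{ij}H_{ii}-d_1h\Big|\le\frac{Cu}{\eta}.
\end{equation*}
\end{thm}

Local laws for variance profiles were proved in \cite{EKYY}, and at the hard edge in \cite{AjEK,AlEK}. At the hard edge these results rely on spectral or mean-field properties of the profile. Theorem \ref{local} uses only its row and column sums.

To prove Theorem \ref{main} we set aside a fraction $(d_1-d_2)/d_1$ of the rows. The remaining matrix has almost equal row and column sums, and Theorem \ref{local} bounds its resolvent. We then put the rows back in random order while moving a barrier below the spectrum.

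Both parts build on known methods. The proof of Theorem \ref{local} follows the resolvent along a characteristic of \eqref{MP}; for this method see \cite{vSW}, and \cite{YY} for band matrices. The barrier method is due to Batson, Spielman and Srivastava \cite{BSS}, and was adapted to random isotropic rows in \cite{SV,Ya,CT}. Our rows have different covariances, and we use a separate potential for each of them. The Gaussian linearization in Lemma \ref{lower} is taken from the fixed-vector estimate in \cite{GT}.

By scaling, we take $K=1$ from now on. Then $b_{ij}\le1$. We write $\|\cdot\|$ for the operator norm, $\preceq$ for the order of symmetric matrices, and $\e_j$ for the coordinate vectors.

\section{Proof of Theorem \ref{local}}
\subsection{Quadratic forms}\label{quad}
In this subsection $\x=(x_j)$ has independent centered coordinates with $\E x_j^2=b_j$ and $\E x_j^4\le b_j$. It follows that $b_j\le1$ and $\E|x_j|^3\le b_j$. We put $\D=\diag(b_j)$. The matrices $\A,\B$ are deterministic and positive semidefinite.

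\begin{lem}\label{cov}
We have
\begin{align}
\Cov(\x^*\A\x,\x^*\B\x)&\le\big(2\|\D^{1/2}\B\D^{1/2}\|+\max_jB_{jj}\big)\Tr\D\A,\label{cov1}\\
\E|\x^*\A\D\B\x|&\le\|\A\|\Tr\D\B.\label{cov2}
\end{align}
In particular, $\Var(\x^*\A\x)\le3\|\A\|\Tr\D\A$.
\end{lem}
\begin{proof}
The covariance equals $2\Tr\D\A\D\B+\sum_j(\E x_j^4-3b_j^2)A_{jj}B_{jj}$, which gives \eqref{cov1}. Next write $\x=\D^{1/2}\z$ with $\E\z\z^*\preceq\Id$. By the singular value decomposition and the Cauchy--Schwarz inequality, $\E|\z^*\mathbf M\z|$ is at most the trace norm of $\mathbf M$. Apply this to $\mathbf M=(\D^{1/2}\A\D^{1/2})(\D^{1/2}\B\D^{1/2})$.
\end{proof}

\begin{lem}\label{lower}
Let $\ep\in(0,1)$ and $\|\A\|\le\gamma$. Then, with $C,c>0$ depending on $\ep$ only,
\begin{equation*}
\Pr\{\x^*\A\x\le(1-\ep)\Tr\D\A\}\le C\exp\{-c\gamma^{-1}\Tr\D\A\}.
\end{equation*}
\end{lem}
\begin{proof}
Put $\delta=\ep/10$, $\lambda=\delta^4/\gamma$ and $m=\lambda\Tr\D\A$. We may assume that $m\ge1$. Let $\Lambda(s)=\min\{|s|,(2\delta-|s|)_+\}$. Taylor's formula, used for $|s|\le2\delta$, shows that the characteristic function of $x_j$ satisfies
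\begin{equation*}
|\varphi_j(s)|\le\exp\{-(1-\delta)b_j\Lambda(s)^2/2\},\qquad s\in\mathbb R.
\end{equation*}
Let $\zeta$ be a centered Gaussian vector with covariance $\lambda\A$, and put $Y=(\sum_jb_j\Lambda(\zeta_j)^2)^{1/2}$. Then
\begin{equation*}
\E e^{-\lambda\x^*\A\x/2}=\E\prod_j\varphi_j(\zeta_j)\le\E e^{-(1-\delta)Y^2/2}.
\end{equation*}
Since $\Lambda(s)^2\ge s^2-s^4/\delta^2$ and $\E\zeta_j^2\le\delta^4$, we have $\E Y^2\ge(1-3\delta^2)m$. Moreover, $Y$ is a $\delta^2$-Lipschitz function of a standard Gaussian vector. Hence $\Var Y\le\delta^4$ and $\E Y\ge(1-4\delta^2)\sqrt m$. The inequality $Y^2\ge2\sqrt m\,Y-m$ and Gaussian concentration now give
\begin{equation*}
\E e^{-(1-\delta)Y^2/2}\le\exp\Big\{-(1-\delta)(1-8\delta^2)\frac m2+\delta^4\frac m2\Big\}\le e^{-(1-2\delta)m/2}.
\end{equation*}
By Markov's inequality the probability in question is at most $e^{-(\ep-2\delta)m/2}$.
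\end{proof}

The next bound is linear in $\A$. This is essential below, and it would be lost by applying the Cauchy--Schwarz inequality to the covariance.

\begin{lem}\label{smooth}
Let $\Tr\D\B\le1$ and $\|\B\|\le\gamma$. Let $f\in C^2(\mathbb R)$ satisfy $|f'|,|f''|\le1$. Then, with an absolute constant $C$,
\begin{equation*}
|\Cov(\x^*\A\x,f(\x^*\B\x))|\le C\gamma\Tr\D\A.
\end{equation*}
\end{lem}
\begin{proof}
By linearity we may take $\A=\mathbf a\mathbf a^*$. Put $Q=\x^*\B\x$. We shall use the bounds $B_{jj}^2\le(\B^2)_{jj}\le\gamma B_{jj}$ and $|B_{jl}|\le\sqrt{B_{jj}B_{ll}}\le\gamma$.

Replacing $x_j$ by zero changes $Q$ by $B_{jj}x_j^2+2x_jy$, where $y$ is independent of $x_j$ and $\E y^2\le\gamma^2$. Therefore
\begin{equation}\label{diag}
|\Cov(x_j^2,f(Q))|\le\E(x_j^2+b_j)(\gamma x_j^2+2|x_jy|)\le6\gamma b_j.
\end{equation}
For $j\ne l$ write
\begin{equation*}
Q=Q_0+\alpha_j+\alpha_l+2B_{jl}x_jx_l,\qquad \alpha_j=B_{jj}x_j^2+2x_jy_j,
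\end{equation*}
with $\alpha_l$ defined likewise. Here $(Q_0,y_j,y_l)$ is independent of $(x_j,x_l)$, and $\E y_j^2\le\gamma B_{jj}$, $\E y_l^2\le\gamma B_{ll}$. Terms that do not involve both $x_j$ and $x_l$ are orthogonal to $x_jx_l$. Taking a second difference of $f$, we get
\begin{equation*}
|\E x_jx_lf(Q_0+\alpha_j+\alpha_l)|\le\E|x_j\alpha_jx_l\alpha_l|\le9\gamma b_jb_l\sqrt{B_{jj}B_{ll}}.
\end{equation*}
Furthermore,
\begin{multline*}
|f(Q)-f(Q_0+\alpha_j+\alpha_l)-2B_{jl}x_jx_lf'(Q_0)|\\
\le C|B_{jl}x_jx_l|\big(|\alpha_j|+|\alpha_l|+|B_{jl}x_jx_l|\big).
\end{multline*}
After multiplication by $|x_jx_l|$, the right side has expectation at most $C\gamma b_jb_l|B_{jl}|$. Only moments up to order four occur here. Also $\E|f'(Q_0)-f'(Q)|\le C\gamma$. It follows that
\begin{equation*}
\E x_jx_lf(Q)=2b_jb_lB_{jl}\E f'(Q)+O\big(\gamma b_jb_l\sqrt{B_{jj}B_{ll}}\big).
\end{equation*}
Multiply by $a_ja_l$ and sum over $j\ne l$. The first term contributes at most
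\begin{equation*}
2\Big|\mathbf a^*\D\B\D\mathbf a-\sum_ja_j^2b_j^2B_{jj}\Big|\le2\gamma\,\mathbf a^*\D\mathbf a.
\end{equation*}
The second contributes at most $C\gamma(\sum_j|a_j|b_j\sqrt{B_{jj}})^2\le C\gamma\,\mathbf a^*\D\mathbf a\,\Tr\D\B$. Together with \eqref{diag}, this proves the lemma.
\end{proof}

\subsection{The interpolation}
Until the end of the proof of Theorem \ref{local}, the constants $C,c$ depend on $M$ only. In particular they do not depend on the small constant $c_0$, which is chosen last. Put $d=d_2$ and $\omega=\eta\sqrt d$. Since $1\le u\le c_0\omega$, the number $\omega$ is large. All row and column sums lie in $[d/2,Cd]$, and hence $d\le2n$.

By \eqref{MP}, $gh\le1/d$ and $0\le h-g=(d_1-d_2)gh/\eta\le M/\sqrt d$. Thus $g\le h\le C/\sqrt d$. Using \eqref{MP} again, we get $g\asymp h\asymp d^{-1/2}$.

Let $V$ be the disjoint union of the sets of row and column indices. The letter $i$ always denotes a row, $j$ a column, and $l,v$ arbitrary elements of $V$. Extend $(b_{ij})$ to a symmetric array on $V$ that vanishes between two rows and between two columns. Put $\D_l=\diag(b_{lv})_{v\in V}$. For $t\in[0,1]$ define
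\begin{gather*}
f_i=d_2g,\qquad f_j=d_1h,\qquad r_v=\eta+(1-t)f_v,\\
\theta=1-t+\eta/\max_vf_v,\qquad \mu=\theta\sqrt d.
\end{gather*}
Then
\begin{equation}\label{scales}
f_v\asymp\sqrt d,\qquad \theta f_v\le r_v\asymp\mu,\qquad c\omega\le d\theta\le Cd.
\end{equation}
Write $\rho$ for the common value of the $r_i$ and $\kappa$ for that of the $r_j$. We study
\begin{equation*}
\R=\begin{pmatrix}\rho\Id&\sqrt t\,\X\\ \sqrt t\,\X^*&-\kappa\Id\end{pmatrix}^{-1},\qquad \T^l=\R\D_l\R.
\end{equation*}
The diagonal blocks of $\R$ are $(\rho\Id+t\X\X^*/\kappa)^{-1}$ and $-(\kappa\Id+t\X^*\X/\rho)^{-1}$. They equal $h\Id$ and $-g\Id$ at $t=0$, and $\mathbf H$ and $-\mathbf G$ at $t=1$. With $\mathbf J=\diag(\Id,-\Id)$ we have $\mathbf J\R+\R\mathbf J=2\R\diag(r_v)\R$. Consequently,
\begin{equation}\label{ward}
\sum_vr_vR_{lv}^2=|R_{ll}|,\qquad\|\R\|\le C/\mu.
\end{equation}
The quantities to be controlled are
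\begin{equation*}
F_l=\sum_vb_{lv}|R_{vv}|,\qquad w_l=d\theta\Big(\frac{F_l}{f_l}-1\Big)=\nu_l\Tr\D_l\R-d\theta,
\end{equation*}
where $\nu_i=-d\theta/f_i$ and $\nu_j=d\theta/f_j$. Note that $|\nu_l|\le C\mu$.

Choose a $C^2$ function $\chi$ that equals the identity on $[0,e^u]$, is constant on $[2e^u,\infty)$, and satisfies $0\le\chi'\le1$ and $|\chi''|\le Ce^{-u}$. Put
\begin{equation*}
\Phi=\Phi(w)=\sum_l\cosh w_l,\qquad \phi_l(w)=\chi'(\Phi(w))\sinh w_l.
\end{equation*}
We shall derive a differential inequality for $\E\chi(\Phi)$. The symbol $\Upsilon$ stands for any term bounded by $|V|^Ce^{u-c\omega}$.

Fix a row $i$, and regard it as a vector $\x\in\mathbb R^V$ supported on the column indices. Its covariance is $\D_i$. Let $\R^{(i)}$ be defined as $\R$ with this row of $\X$ deleted, and extend it by zeros to $V\times V$. It also satisfies \eqref{ward}. Put
\begin{equation*}
Q=-\x^*\R^{(i)}\x,\qquad P_l=\x^*\R^{(i)}\D_l\R^{(i)}\x,\qquad \z=\e_i-\sqrt t\,\R^{(i)}\x.
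\end{equation*}
Both $Q$ and $P_l$ are nonnegative quadratic forms in the entries of row $i$. Schur's formula gives
\begin{equation}\label{schur}
R_{ii}=(\rho+tQ)^{-1},\qquad \R=\R^{(i)}+R_{ii}\z\z^*.
\end{equation}
Since $\z^*\D_l\z=b_{li}+tP_l$, it follows that
\begin{equation}\label{trace}
\Tr\D_l\R=\Tr\D_l\R^{(i)}+\frac{b_{li}+tP_l}{\rho+tQ},\qquad T^l_{ii}=R_{ii}^2(b_{li}+tP_l).
\end{equation}
From $\R\e_i=R_{ii}\z$ and \eqref{ward} we obtain the deterministic bound
\begin{equation}\label{rank}
0\le\frac{b_{li}+tP_l}{\rho+tQ}\le R_{ii}\|\z\|_2^2\le\frac C\mu.
\end{equation}

We now differentiate $\Tr\D_l\R$ in $t$. By \eqref{trace}, the factor $\sqrt t$ in row $i$ contributes $R_{ii}P_l-T^l_{ii}Q$. The parameters $\rho$ and $\kappa$ contribute $\sum_if_iT^l_{ii}-\sum_jf_jT^l_{jj}$. Since $\sum_iR_{ii}\Tr\D_i\T^l=\sum_jT^l_{jj}F_j$, we find
\begin{equation}\label{deriv}
\frac d{dt}\Tr\D_l\R=\sum_jT^l_{jj}(F_j-f_j)-\sum_iT^l_{ii}(F_i-f_i)+\sum_i\mathcal E_{li},
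\end{equation}
where, with $P_l$ and $Q$ formed from row $i$,
\begin{equation*}
\mathcal E_{li}=R_{ii}(P_l-\Tr\D_i\T^l)-T^l_{ii}(Q-F_i).
\end{equation*}

\subsection{The contribution of one row}
\begin{lem}\label{row}
For every $t\in[0,1]$ and $v\in V$,
\begin{equation}\label{entry}
\Pr\{\Phi\le2e^u,\ |R_{vv}|>C/\sqrt d\}\le Ce^{-c\omega}.
\end{equation}
For every $t\in[0,1]$ and every row $i$,
\begin{equation}\label{rowbound}
\Big|\E\sum_l\phi_l(w)\nu_l\mathcal E_{li}\Big|\le\frac Cd\,\E\,\Ind\{\Phi\le Ce^u\}\sum_l(b_{li}+\Tr\D_i\T^l)\cosh w_l+\Upsilon.
\end{equation}
\end{lem}
\begin{proof}
Let $\E_i$ denote expectation over row $i$, and put $\overline Q=\E_iQ$ and $\overline P_l=\E_iP_l$. Define $\overline w_l$ in the same way as $w_l$, but with $P_l,Q$ replaced by $\overline P_l,\overline Q$ in the first formula of \eqref{trace}. The vector $\overline w$ does not depend on row $i$. Clearing the denominator in \eqref{rank} and applying $\E_i$, we see that the fraction is still at most $C/\mu$ after this replacement. Hence
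\begin{equation}\label{close}
\max_l|w_l-\overline w_l|\le C.
\end{equation}
In particular, $\Phi(w)\le2e^u$ implies $\Phi(\overline w)\le Ce^u$. All $\phi_l(w)$ vanish when $\Phi(w)>2e^u$. We may therefore fix the other rows and assume that $\Phi(\overline w)\le Ce^u$.

Under this assumption $|w_i|\le u+C\le d\theta/4$. Also $|\overline Q-F_i|\le C/\mu\le f_i/4$, by \eqref{trace} and \eqref{rank}. Thus $f_i/2\le\overline Q\le2f_i$ and
\begin{equation*}
\overline R:=(\rho+t\overline Q)^{-1}\le C/\sqrt d.
\end{equation*}
Let $\Omega=\{Q\ge\overline Q/2\}$. By Lemma \ref{lower}, its complement has conditional probability at most $Ce^{-c\mu\sqrt d}\le Ce^{-c\omega}$. On $\Omega$ we have $R_{ii}\le2\overline R$. This proves \eqref{entry} for rows. The proof for columns is the same, with the two sides of $V$ interchanged.

The conditional second moments of $\mathcal E_{li}$, $P_l$ and $Q$ are at most $|V|^C$, and $|\phi_l|\le2e^u$. By the Cauchy--Schwarz inequality, all integrals over the complement of $\Omega$ below contribute only $\Upsilon$.

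Put $S_l=b_{li}+\overline P_l$. By \eqref{ward},
\begin{equation}\label{S}
S_l\le1+\Tr\D_i(\R^{(i)})^2\le1+C\overline Q/\mu\le C/\theta.
\end{equation}
We split $\mathcal E_{li}=\mathcal E_l'+\mathcal E_l''$, where
\begin{align*}
\mathcal E_l'&=R_{ii}(P_l-\overline P_l)-T^l_{ii}(Q-\overline Q),\\
\mathcal E_l''&=R_{ii}(\overline P_l-\Tr\D_i\T^l)-T^l_{ii}(\overline Q-F_i).
\end{align*}
With $q=t\overline R(Q-\overline Q)$, formulas \eqref{schur} and \eqref{trace} give
\begin{equation}\label{Eprime}
\mathcal E_l'=(1+q)^{-2}\big[\overline R(P_l-\overline P_l)-\overline R^2(b_{li}+t\overline P_l)(Q-\overline Q)\big].
\end{equation}

\emph{Step 1: the mean of $\mathcal E_l'$.} On $\Omega$ we have $q\ge-1/2$. Let $\psi$ be a fixed function, bounded together with its first two derivatives, such that $\psi(s)=(1+s)^{-2}$ for $s\ge-1/2$. The form $t\overline RQ$ has mean at most one, and its matrix has norm at most $C/(\mu\sqrt d)$. Lemma \ref{smooth} yields
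\begin{equation*}
|\E_i(P_l-\overline P_l)\psi(q)|\le\frac{C\overline P_l}{\mu\sqrt d},\qquad
|\E_i(Q-\overline Q)\psi(q)|\le\frac C\mu.
\end{equation*}
Therefore
\begin{equation}\label{step1}
\Big|\E_i\Ind_\Omega\sum_l\phi_l(\overline w)\nu_l\mathcal E_l'\Big|\le\frac Cd\sum_lS_l\cosh\overline w_l+\Upsilon.
\end{equation}

\emph{Step 2: replacing $\overline w$ by $w$.} Let $Z_l=|P_l-\overline P_l|+d^{-1/2}S_l|Q-\overline Q|$. By Lemma \ref{cov} and \eqref{S},
\begin{equation*}
\E_iZ_l^2\le\frac{CS_l}{\mu^2}+\frac{CS_l^2}{d\theta}\le\frac{CS_l}{\mu^2}.
\end{equation*}
On $\Omega$, formulas \eqref{trace} and \eqref{Eprime} show that $|w_l-\overline w_l|+|\nu_l\mathcal E_l'|\le C\mu Z_l/\sqrt d$. Hence
\begin{equation*}
\E_i\Ind_\Omega|\nu_l\mathcal E_l'|\,|w_v-\overline w_v|\le C(S_l+S_v)/d.
\end{equation*}
Since $|\chi''(s)|\le C/s$, the mean value theorem and \eqref{close} give
\begin{equation*}
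|\phi_l(w)-\phi_l(\overline w)|\le C\cosh\overline w_l\Big(|w_l-\overline w_l|+\sum_v\frac{\cosh\overline w_v}{\Phi(\overline w)}|w_v-\overline w_v|\Big).
\end{equation*}
The last two bounds imply
\begin{equation}\label{step2}
\E_i\Ind_\Omega\sum_l|\phi_l(w)-\phi_l(\overline w)|\,|\nu_l\mathcal E_l'|\le\frac Cd\sum_lS_l\cosh\overline w_l.
\end{equation}

\emph{Step 3: the term $\mathcal E_l''$.} We use \eqref{schur} together with $\D_i\e_i=\R^{(i)}\e_i=0$ and obtain
\begin{equation*}
\Tr\D_i\T^l-\overline P_l=2tR_{ii}\,\x^*\R^{(i)}\D_i(\R^{(i)}\D_l\R^{(i)})\x+R_{ii}^2(b_{li}+tP_l)\,\z^*\D_i\z.
\end{equation*}
Only the column blocks of $\R^{(i)}$ and $\R^{(i)}\D_l\R^{(i)}$ enter the first term, so \eqref{cov2} applies to it. In the second term, $R_{ii}\z^*\D_i\z\le C/\mu$ by \eqref{rank}. Thus
\begin{equation}\label{back}
\E_i\Ind_\Omega|\Tr\D_i\T^l-\overline P_l|\le\frac{CS_l}{\mu\sqrt d}.
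\end{equation}
We also have $\E_i\Ind_\Omega T^l_{ii}\le CS_l/d$ and $|\overline Q-F_i|\le C/\mu$. Consequently,
\begin{equation}\label{step3}
\E_i\Ind_\Omega\sum_l|\phi_l(w)\nu_l\mathcal E_l''|\le\frac Cd\sum_lS_l\cosh\overline w_l.
\end{equation}

Finally, $\mu\sqrt d\ge c\omega$ is large, so \eqref{back} implies $S_l\le2\E_i(b_{li}+\Tr\D_i\T^l)$. Insert this into \eqref{step1}, \eqref{step2} and \eqref{step3}, and use \eqref{close} to pass from $\overline w$ to $w$. Integrating over the other rows proves \eqref{rowbound}.
\end{proof}

\subsection{The differential inequality}
\begin{proof}[Proof of Theorem \ref{local}]
Put $p_{lv}=\theta f_vT^l_{vv}/f_l\ge0$. By \eqref{deriv},
\begin{equation*}
\Big|\frac{dw_l}{dt}+\frac{w_l}\theta-\nu_l\sum_i\mathcal E_{li}\Big|\le\frac1\theta\sum_vp_{lv}|w_v|.
\end{equation*}
From \eqref{scales} and \eqref{ward} we get
\begin{equation}\label{kernel}
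\sum_vp_{lv}\le\frac{F_l}{f_l}=1+\frac{w_l}{d\theta},\qquad
\sum_lp_{lv}\le Cd\theta(\R^2)_{vv}\le C\sqrt d\,|R_{vv}|.
\end{equation}
The leading constant in the first bound is exactly one, so it cancels against the term $w_l/\theta$. This is why no spectral gap is needed. Indeed,
\begin{equation*}
\sum_vp_{lv}|w_v|-|w_l|\le\sum_vp_{lv}(|w_v|-|w_l|)+\frac{w_l^2}{d\theta},
\end{equation*}
and $|\sinh w_l|(|w_v|-|w_l|)\le\cosh w_v$ by convexity. Hence
\begin{equation*}
\frac{d\Phi}{dt}\le\frac{C\sqrt d}\theta\sum_v|R_{vv}|\cosh w_v+\frac{\max_lw_l^2}{d\theta^2}\,\Phi+\sum_{l,i}\nu_l\mathcal E_{li}\sinh w_l.
\end{equation*}

Multiply by $\chi'(\Phi)$ and take expectations. Differentiation under the expectation is allowed, because the derivative is bounded by a deterministic multiple of $1+\sum X_{ij}^2$. We treat the first term by \eqref{entry}, using $|R_{vv}|\le C\sqrt d$ on the exceptional event. We treat the last term by \eqref{rowbound}. On the event $\{\Phi\le Ce^u\}$ we have $\Phi\le C\chi(\Phi)$, $|w_l|\le Cu$ and $F_l\le2f_l$. On this event \eqref{ward} also gives
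\begin{equation*}
\sum_i(b_{li}+\Tr\D_i\T^l)\le Cd(1+\Tr\T^l)\le Cd(1+F_l/\mu)\le Cd/\theta.
\end{equation*}
We arrive at
\begin{equation*}
\frac d{dt}\E\chi(\Phi)\le C\Big(\frac1\theta+\frac{u^2}{d\theta^2}\Big)\E\chi(\Phi)+\Upsilon.
\end{equation*}
By \eqref{scales}, the integral of the bracket over $[0,1]$ is at most $\log(Cd)+Cu^2/\omega\le\log(Cd)+Cc_0u$. At $t=0$ the assumption on the row and column sums gives $|w_l|\le Cc_0u$. Gronwall's inequality shows that, at $t=1$,
\begin{equation*}
\E\chi(\Phi)\le|V|^Ce^{Cc_0u}(1+e^{u-c\omega})\le|V|^{C}e^{u/2},
\end{equation*}
provided that $c_0$ is small. Therefore $\Pr\{\Phi\ge e^u\}\le|V|^Ce^{-u/2}$. Outside this event $|w_l|\le2u$ for all $l$, so that $|F_l-f_l|\le Cu\sqrt d/\omega=Cu/\eta$.
\end{proof}

When $d_1=d_2=d$, we have $g=h$ and $g(\eta+dg)=1$. In this case we need a bound for individual entries.

\begin{cor}\label{square}
Let $\ep\in(0,1)$ and $M\ge1$. There are $C,c>0$, depending on $\ep$ and $M$, such that the following holds. If $0<\eta\le M\sqrt d$ and all row and column sums are within $c\eta\sqrt d$ of $d$, then
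\begin{equation*}
\Pr\{\max_jG_{jj}>(1+\ep)g\}\le(N+n)^Ce^{-c\eta\sqrt d}.
\end{equation*}
\end{cor}
\begin{proof}
Let $u$ be a sufficiently small multiple of $\eta\sqrt d$. The claim is trivial if $u<1$. Otherwise Theorem \ref{local} shows that, with the required probability, $\sum_ib_{ij}H_{ii}\ge(1-\ep/4)dg$ for all $j$.

Let $\x$ be the $j$-th column, and let $\mathbf H^{(j)}$ be defined without this column. Then $\mathbf H^{(j)}\succeq\mathbf H$ and $G_{jj}=(\eta+\x^*\mathbf H^{(j)}\x)^{-1}$. The event $\{\sum_ib_{ij}H^{(j)}_{ii}\ge(1-\ep/4)dg\}$ does not depend on $\x$. On this event, Lemma \ref{lower} with $\gamma=1/\eta$ gives $\x^*\mathbf H^{(j)}\x\ge(1-\ep/2)dg$, except with conditional probability $Ce^{-c\eta\sqrt d}$. Then $G_{jj}\le g/(1-\ep/2)\le(1+\ep)g$. A union bound over $j$ completes the proof.
\end{proof}

\section{The smallest singular value}
The next proposition measures how far additional rows raise the smallest eigenvalue.

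\begin{prop}\label{add}
Let $\x_i\in\mathbb R^n$, $i\in I$, be finitely many independent vectors of the type considered in Section \ref{quad}. Suppose that their covariances $\D_i$ satisfy $\sum_i\D_i\succeq k\Id$. Let $\A$ be a deterministic positive definite matrix, and let $a\ge1$ and $m>0$ satisfy
\begin{equation*}
1+\max_i\Tr\D_i\A^{-1}\le a,\qquad\|\A^{-1}\|\le a/m.
\end{equation*}
Then for every $\ep\in(0,1)$, with $C,c>0$ depending on $\ep$ only,
\begin{equation*}
\Pr\Big\{\lambda_{\min}\Big(\A+\sum_{i\in I}\x_i\x_i^*\Big)\le(1-\ep)\frac ka\Big\}\le C(|I|+n)e^{-c\min\{k,m\}}.
\end{equation*}
\end{prop}

For the proof we fix the parameters
\begin{equation*}
\delta=\ep/15,\qquad L=\delta^2m/4,\qquad a_*=(1+3\delta)a,\qquad\lambda=\delta L/a_*.
\end{equation*}
We may assume that $L\ge\delta^{-2}$, since otherwise the claim is trivial.

\subsection{A potential}
For a nonzero matrix $\F\succeq0$ define
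\begin{equation*}
U(\F)=\min_{\beta>\|\F\|}\big\{L\beta+\Tr\F(\Id-\F/\beta)^{-1}\big\}.
\end{equation*}

\begin{lem}\label{pot}
The minimum is attained at a unique point $\beta$, which depends smoothly on $\F$ and satisfies $\Tr\F^2(\beta\Id-\F)^{-2}=L$. Moreover,
\begin{equation}\label{pot1}
L\|\F\|\le L\beta\le U(\F)\le\big(\sqrt{\Tr\F}+\sqrt{L\|\F\|}\big)^2.
\end{equation}
For every symmetric $\W$ with $\Tr\W^2\le L$,
\begin{equation}\label{pot2}
\Tr\F(\Id+\W)^2\le U(\F).
\end{equation}
\end{lem}
\begin{proof}
The function being minimized equals $L\beta+\Tr\F+\Tr\F^2(\beta\Id-\F)^{-1}$. It has a positive second derivative and tends to infinity at both ends of the interval. This gives the first assertion. For the upper bound in \eqref{pot1}, evaluate the function at $\|\F\|+(\|\F\|\Tr\F/L)^{1/2}$. Finally, completing the square,
\begin{align*}
\Tr\F(\Id+\W)^2-\beta\Tr\W^2&=\Tr\F+2\Tr\F\W-\Tr\W(\beta\Id-\F)\W\\
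&\le\Tr\F+\Tr\F^2(\beta\Id-\F)^{-1},
\end{align*}
which proves \eqref{pot2}.
\end{proof}

Let $\mathcal D$ consist of the nonzero $\D_i$, $i\in I$, and the projections $\e_j\e_j^*$, $j\le n$. For $\D\in\mathcal D$ and $\B\succ0$ put
\begin{equation}\label{UD}
U_{\D}(\B)=U(\B^{-1/2}\D\B^{-1/2})=\min_\beta\big\{L\beta+\Tr\D(\B-\D/\beta)^{-1}\big\},
\end{equation}
where $\beta>0$ is restricted by $\B\succ\D/\beta$.

\begin{lem}\label{jump}
Suppose that $1+U_{\D'}(\B)\le a_*$ for all $\D'\in\mathcal D$. Fix $\D\in\mathcal D$, let $\beta$ be the minimizer in \eqref{UD}, and put $\Gamma=(\B-\D/\beta)^{-1}$ and $\Theta=\Gamma\D\Gamma$. Then $\frac d{ds}U_{\D}(\B-s\Id)|_{s=0}=\Tr\Theta$. Moreover, for every $i\in I$,
\begin{equation*}
\E\exp\big\{\lambda\big(U_{\D}(\B+\x_i\x_i^*)-U_{\D}(\B)\big)\big\}\le1-\frac{\lambda\Tr\D_i\Theta}{(1+9\delta)a_*}.
\end{equation*}
\end{lem}
\begin{proof}
The first claim follows by differentiating \eqref{UD} at the minimizer. For the second we may assume that $\Tr\D_i\Theta>0$, since $U_{\D}$ is decreasing. Write $\x=\x_i$. Keeping the same $\beta$ and using the Sherman--Morrison formula, we get
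\begin{equation*}
U_{\D}(\B)-U_{\D}(\B+\x\x^*)\ge\frac{\x^*\Theta\x}{1+\x^*\Gamma\x}.
\end{equation*}
Put $\Sigma=\Gamma+\lambda\Theta$. Since $1-e^{-s}\ge s/(1+s)$ for $s\ge0$, it suffices to show that
\begin{equation}\label{goal}
\E\frac{\x^*\Theta\x}{1+\x^*\Sigma\x}\ge\frac{\Tr\D_i\Theta}{(1+9\delta)a_*}.
\end{equation}

Let $\F=\B^{-1/2}\D\B^{-1/2}$ and $\W=\F(\beta\Id-\F)^{-1}$. Then $\W\succeq0$, $\Tr\W^2=L$, and
\begin{equation*}
\Gamma=\B^{-1/2}(\Id+\W)\B^{-1/2},\qquad\Theta=\beta\,\B^{-1/2}(\W+\W^2)\B^{-1/2}.
\end{equation*}
By \eqref{pot1}, $\lambda\beta\le\delta$. Take any $\D'\in\mathcal D$ and put $\F'=\B^{-1/2}\D'\B^{-1/2}$. Inequality \eqref{pot2} applies to $\F'$ and this same matrix $\W$. Together with \eqref{pot1}, it gives
\begin{align*}
\Tr\D'\Sigma&\le\Tr\F'(\Id+\W)^2\le a_*-1,\\
\|\D'^{1/2}\Sigma\D'^{1/2}\|&\le(1+\sqrt L)\|\F'\|+\delta\Tr\F'(\Id+\W)^2\le3\delta a_*.
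\end{align*}
We use these bounds with $\D'=\D_i$ and with $\D'=\e_j\e_j^*$. By \eqref{cov1},
\begin{equation*}
\E(\x^*\Theta\x)(1+\x^*\Sigma\x)\le(1+9\delta)a_*\Tr\D_i\Theta.
\end{equation*}
Since $\E\x^*\Theta\x=\Tr\D_i\Theta$, the Cauchy--Schwarz inequality yields \eqref{goal}.
\end{proof}

\subsection{Adding rows}
\begin{proof}[Proof of Proposition \ref{add}]
Let $\tau_i$, $i\in I$, be independent standard exponential variables, independent of the vectors. The vector $\x_i$ is revealed at time $\tau_i$. Define
\begin{gather*}
\gamma(t)=\lambda_{\min}\Big(\sum_{i:\,\tau_i>t}\D_i\Big),\qquad\ell(t)=\frac1{(1+9\delta)a_*}\int_0^t\gamma(s)\,ds,\\
\B_t=\A+\sum_{i:\,\tau_i\le t}\x_i\x_i^*-\ell(t)\Id.
\end{gather*}
Since $L\|\A^{-1}\|\le\delta^2a/4$, inequality \eqref{pot1} gives
\begin{equation}\label{start}
1+U_{\D}(\A)\le(1+2\delta)a=a_*-\delta a,\qquad\D\in\mathcal D.
\end{equation}
Let $\tau$ be the first time at which $1+\max_{\D}U_{\D}(\B_t)$ reaches $a_*$. The potentials jump only downwards, and $\lambda_{\min}(\B_t)$ decreases only continuously. Before $\tau$, the potentials with $\D=\e_j\e_j^*$ ensure that $\Tr\B_t^{-1}\le na_*$. So $\B_t$ remains positive definite up to and including time $\tau$.

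Fix $\D\in\mathcal D$ and put $Y_t=\exp\{\lambda U_{\D}(\B_{t\wedge\tau})\}$. This process is bounded. Each absent vector arrives at rate one. By Lemma \ref{jump}, the drift of $Y_t$ for $t<\tau$ is at most
\begin{equation*}
\frac{\lambda Y_t}{(1+9\delta)a_*}\Big(\gamma(t)\Tr\Theta-\sum_{i:\,\tau_i>t}\Tr\D_i\Theta\Big)\le0.
\end{equation*}
Thus $Y_t$ is a supermartingale. The maximal inequality and \eqref{start} give
\begin{equation}\label{stop}
\Pr\{\tau<\infty\}\le|\mathcal D|e^{-\lambda\delta a}\le(|I|+n)e^{-\delta^4m/8}.
\end{equation}
If $\tau=\infty$, then $\A+\sum_i\x_i\x_i^*\succ\ell(\infty)\Id$.

It remains to estimate $\ell(\infty)$. The matrices $\D_i$ are diagonal with entries in $[0,1]$. By Chernoff's inequality, with probability at least $1-Cne^{-ck}$,
\begin{equation*}
\gamma(r\delta)\ge(1-\delta)ke^{-r\delta},\qquad r=1,\ldots,\lceil\delta^{-1}\log\delta^{-1}\rceil.
\end{equation*}
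As $\gamma$ is nonincreasing, this implies $\int_0^\infty\gamma\ge(1-\delta)^3k$. Hence $\ell(\infty)\ge(1-15\delta)k/a$. Together with \eqref{stop}, this proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
The constants may now depend on $\ep$, which we take to be small. It is enough to prove the claim with an absolute multiple of $\ep$ in place of $\ep$. Note that $n<N$ and $d_1\le N$.

Replacing $d_2$ by $\max\{d_2,\ep^2d_1\}$ multiplies each of $\sqrt{d_1}-\sqrt{d_2}$ and $d_1-d_2$ by a factor of at least $1-\ep$. We may therefore assume that $y:=d_2/d_1\ge\ep^2$. Put
\begin{equation*}
k=d_1-d_2,\qquad s=\sqrt{d_1}-\sqrt{d_2}.
\end{equation*}
We may also assume that $k$ exceeds a large multiple of $\log N$, since otherwise the bound is trivial.

\emph{Step 1: equalizing the sums.} Multiply each column by a factor in $(0,1]$ so that its sum becomes $d_1$. Append $\lceil d_1^2/d_2\rceil$ zero rows. Let $\Delta_i=d_2-\sum_jb_{ij}\ge0$ be the deficit of row $i$, and let $\Delta=\sum_i\Delta_i\ge d_1^2$. Append $n'=\lceil\Delta/d_1\rceil\ge d_1$ columns whose entries are independent and take the values $\pm\sqrt{\Delta_i/n'}$ with equal probability.

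None of these operations increases the smallest singular value, and \eqref{mom} still holds with $K=1$. All row sums now equal $d_2$, and all column sums lie in $[d_1-1,d_1]$. Both dimensions are at most $CN$. We keep the notation $\X$ for the new matrix.

\emph{Step 2: setting rows aside.} Let $\delta\in(0,\ep)$ be a small constant depending on $\ep$. Select each row independently with probability $k/d_1$. By Chernoff's inequality and a union bound, with positive probability the selected set $I$ satisfies
\begin{equation*}
\Big|\sum_{i\in I}b_{ij}-k\Big|\le\delta k\qquad\text{for all }j.
\end{equation*}
Fix such a set $I$, and let $\X_0$ consist of the other rows. Its row sums equal $d_2$, and its column sums are within $2\delta k$ of $d_2$.

\emph{Step 3: the resolvent of $\X_0$.} Choose $\eta=y^{1/4}s$. Then
\begin{equation*}
\eta\le\ep^{-1}\sqrt{d_2},\qquad\eta\sqrt{d_2}=\frac{y^{3/4}k}{1+\sqrt y}\ge\frac{\ep^{3/2}k}2.
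\end{equation*}
The positive solution of $g(\eta+d_2g)=1$ is $g=y^{1/4}/\sqrt{d_2}$, and $\eta g=1-\sqrt y$. Put $\A=\X_0^*\X_0+\eta^2\Id$. If $\delta$ is small enough, Corollary \ref{square} applies to $\X_0$. Hence, with probability at least $1-N^Ce^{-ck}$, we have $(\A^{-1})_{jj}\le(1+\ep)g/\eta$ for all $j$. On this event the covariances $\D_i$ of the rows $i\in I$ satisfy
\begin{equation*}
1+\Tr\D_i\A^{-1}\le(1+\ep)\Big(1+\frac{d_2g}\eta\Big)=\frac{1+\ep}{1-\sqrt y}=:a.
\end{equation*}

\emph{Step 4: putting the rows back.} We have $\|\A^{-1}\|\le a/m$ with $m=a\eta^2\ge\ep k/2$. Condition on $\X_0$ and apply Proposition \ref{add}, with $(1-\delta)k$ in place of $k$. Since $k(1-\sqrt y)=(1+\sqrt y)s^2$, we find that, with probability at least $1-N^Ce^{-ck}$,
\begin{equation*}
\lambda_{\min}(\X^*\X)+\eta^2>(1-\ep)(1-\delta)\frac ka\ge(1-3\ep)(1+\sqrt y)s^2.
\end{equation*}
As $\eta^2=\sqrt y\,s^2$, this gives $\lambda_{\min}(\X^*\X)>(1-6\ep)s^2$, and the theorem follows.\qed

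\subsection{Proof of Theorem \ref{limit}}
The lower bound is contained in Theorem \ref{main}. For the upper bound we keep the notation $k,s,y$. Passing to a subsequence, we may assume that $y\to y_0\in[0,1]$.

If $y_0=0$, then $s^2\sim d_1\to\infty$. The claim then follows from $s_n^2\le\sum_iX_{i1}^2$, because this sum has mean $d_1$ and variance at most $d_1$.

Let $y_0>0$, and define
\begin{equation*}
\psi_N(z)=\frac{s\sqrt{d_1}}n\Tr(\X^*\X+zs^2\Id)^{-1}.
\end{equation*}
For fixed $z\in[1,2]$ apply Theorem \ref{local} with $\eta=s\sqrt z$ and $u=\sqrt{k\log N}$. This is allowed because $\eta\sqrt{d_2}\asymp k$. Sum the resulting estimates over the rows and use $Nd_2=nd_1$. We obtain $\psi_N(z)=(1+o(1))s\sqrt{d_1}\,g/\eta$ in probability.

By \eqref{MP}, $\eta/g=\eta^2+d_1/(1+d_2g/\eta)$. Substituting, we see that $\psi_N(z)$ converges in probability to the positive root of
\begin{equation}\label{quadr}
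zy_0\psi^2+\big(1+\sqrt{y_0}+z(1-\sqrt{y_0})\big)\psi=1.
\end{equation}

Suppose that $\Pr\{s_n^2\ge(1+\ep)s^2\}\ge\ep$ along a subsequence, for some $\ep>0$. By a diagonal argument we can choose a further subsequence and realizations for which $s_n^2\ge(1+\ep)s^2$ and the above convergence holds at all rational $z\in[1,2]$. The corresponding functions $\psi_N$ are analytic in the half-plane $\operatorname{Re}z>-1-\ep$. On each compact subset they are bounded by a fixed multiple of $\psi_N(1)$. By Montel's theorem and the identity theorem, \eqref{quadr} has a solution $\psi$ that is analytic in this half-plane. But \eqref{quadr} implies
\begin{equation*}
\big(2zy_0\psi+1+\sqrt{y_0}+z(1-\sqrt{y_0})\big)^2=(1+z)\big((1+\sqrt{y_0})^2+z(1-\sqrt{y_0})^2\big).
\end{equation*}
The right side has a simple zero at $z=-1$, so it is not the square of an analytic function. This contradiction completes the proof.\qed

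\subsection{Proof of Proposition \ref{opt}}
Write one block as $(\mathbf Y,\mathbf v)$, where $\mathbf v$ is its last column, and put $\z=(\mathbf Y^*\mathbf Y)^{-1}\mathbf Y^*\mathbf v$. Testing on the vector $(-\z,1)$ shows that the smallest singular value of the block is at most $\|\mathbf v-\mathbf Y\z\|_2/\|\z\|_2$.

The numerator and the denominator are independent. The square of the numerator has the law $\chi^2_{k+1}$. The square of the denominator has the law of a ratio $\chi^2_{d-1}/\chi^2_{k+2}$ of independent variables. Hence $\|\z\|_2\ge c_1\sqrt{d/k}$ with probability at least $1/2$, for some absolute $c_1\in(0,1)$. The numerator is at most $c_1t\sqrt k/3$ with probability at least $(c_2t)^{k+1}$.

Since $\sqrt{d_1}-\sqrt{d_2}\ge k/(3\sqrt d)$, each block has a singular value not exceeding $t(\sqrt{d_1}-\sqrt{d_2})$ with probability at least $(ct)^{k+1}$. The blocks are independent, which gives the inequality. For the last assertion, note that $m=N/(d+k)\ge\sqrt N/2$, while $(ct)^{k+1}=N^{-o(1)}$.\qed

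\end{document}
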